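# Additive bases with r(n) ~ c log n, and bases below the logarithmic barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $c>0$ we construct a set $A\subseteq\mathbb N$ whose representation function satisfies $r_A(n)\sim c\log n$, with no exceptional set. This answers a question of Erdős. We also construct a basis with $r_A(n)\ll\log n/\log\log n$. This improves Erdős's bound of 1956 and disproves the strong, logarithmic form of the Erdős–Turán conjecture.

## 1. Introduction

For $A\subseteq\mathbb N=\{0,1,2,\dots\}$ let $r_A(n)=\#\{(a,a')\in A^2:a+a'=n\}$. Erdős [E] showed that a suitable random set has $r_A(n)\asymp\log n$. Two of his problems ask whether this is the limit of what is possible.

1. Can $r_A(n)/\log n$ tend to a finite nonzero limit? Erdős expected that it cannot [B, Problem 66].
2. Must every asymptotic basis of order 2 satisfy $\limsup r_A(n)/\log n>0$? This is the strong form of the Erdős–Turán conjecture [B, Problem 28].

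**Previous results.** Independent random sets give $r_A(n)\sim f(n)$ for regular $f$ with $f(n)/\log n\to\infty$ [ES]. For $f=c\log n$ they give this only outside a set of density zero. Erdős and Sárközy [ES] proved that $r_A(n)=c\log n+o(\sqrt{\log n})$ is impossible.

To my knowledge, the order of the upper bound $O(\log n)$ for a basis has never been improved. Dubickas [D] obtained the constant $2e+\varepsilon$. Táfula conjectured that the limsup in Problem 2 is at least 1, and this case is left open in his recent paper [T]. Ruzsa [R] found a basis with $r_A$ bounded in mean square. His method also gives bases of all finite cyclic groups with bounded representation function, where the best bound is now 128 [DSZ].

**New results.** We settle both problems.

**Theorem 1.** *There is a positive function $\Lambda(n)=o(\log n)$ with the following property. Let $f$ be positive and nondecreasing, with $f(2n)\sim f(n)$, $f(n)/\Lambda(n)\to\infty$, and $f(n)\le(\log n)^2$ for large $n$. Then some $A\subseteq\mathbb N$ satisfies $r_A(n)\sim f(n)$.*

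*In particular, for every $c>0$ there is a set $A$ with $r_A(n)/\log n\to c$.*

**Theorem 2.** *There is a set $A$ with $A+A=\mathbb N$ and $r_A(n)\ll\log n/\log\log n$ for $n\ge3$.*

The original conjecture of Erdős and Turán [ET], that $r_A$ is unbounded for every basis, remains open.

**Method and credits.** Pliego [P], following Cilleruelo [C], confines a random set to the residue classes of a fixed modular basis with few representations. He obtains a loss-free upper tail from moments of order $\log n$, by showing that overlapping configurations are negligible.

Our argument resembles his in these two respects, but we let the modulus grow to $n^{1-o(1)}$. We colour the modular basis, and let each random choice see only the colours of most digits. Then the main part of $r_A(n)$ is one of only $n^{o(1)}$ random variables. The union bound, which is the source of the logarithmic barrier, becomes cheap.

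The difficulty is that different representations must still use different random choices. This leads to a variant of the symmetric colouring problem of Deng, Tidor and Zhao [DTZ]. Our use of norm forms and carry control was prompted by the colourings of Shi and Dong [SD], and I claim no novelty for Lemma 4. Unions of parabolas, and their transfer to cyclic groups, come from [R] and [CRV]. Modular bases are used digit by digit in [JPSZ]. The disjointness arguments go back to Erdős and Tetali [ETe].

Implied constants are absolute unless a subscript shows otherwise. We write $\|\theta\|$ for the distance from $\theta$ to $\mathbb Z$, and $[m]=\{1,\dots,m\}$.

## 2. Coloured modular bases

A *coloured basis modulo $M$* is a finite set $U$ of *labels*, with a value map $v:U\to\{0,\dots,M-1\}$ and a colour map $c:U\to\mathcal C$. We require that a label is determined by its value and its colour.

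A *solution for $n$* is a pair $(u,u')\in U^2$ with $v(u)+v(u')\equiv n\pmod M$. Two different solutions for the same $n$ are *twins* if they have the same ordered pair of colours.

**Proposition 3.** *For every $0<\delta<1$ there is $K\ge1$ with the following property. For all sufficiently large $X$ there is a coloured basis modulo some $M\in[X,4X]$ such that $|U|^2=KM$, $|\mathcal C|^K\le M^\delta$, and for every $n$:*

*(a) the number of solutions lies between $(1-\delta)K$ and $(1+\delta)K$;*

*(b) each solution has at most one twin, and at most $\delta K$ solutions have a twin.*

**Lemma 4.** *Let $q$ be an odd prime and $g\ge1$. There is a map $P:\mathbb F_q^{g^2}\to\mathbb F_q$ with the following property. If $\rho_1^2,\dots,\rho_g^2$ are distinct and nonzero, where $\rho_i\in\mathbb F_q$, and $P(Z+\rho_iW)=P(Z-\rho_iW)$ for all $i$, then $W=0$.*

*Proof.* Identify $\mathbb F_q^{g^2}$ with $\bigoplus_{j=1}^g\mathbb F_{q^{2j-1}}$. Let $P(x)=\sum_jN_j(x_j)$, where $N_j$ is the norm to $\mathbb F_q$. Suppose $W\ne0$, and let $j$ be largest with $W_j\neq0$. The polynomial $P(Z+TW)-P(Z-TW)$ in $T$ has degree $2j-1$ and leading coefficient $2N_j(W_j)\ne0$. So it cannot have the $2g$ roots $\pm\rho_i$. ∎

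### Proof of Proposition 3

**Set-up.** Let $h$ be a prime, large in terms of $\delta$. Put $g=h^6$ and $m=gh$. Let $\chi$ be completely multiplicative, with $\chi(h)=1$ and $\chi(\ell)=(\frac{\ell}{h})$ for primes $\ell\ne h$.

Let $\mathcal P$ be the set of primes $p$ with $(\frac{\ell}{p})=\chi(\ell)$ for all primes $\ell\le m$. By quadratic reciprocity, $\mathcal P$ contains all large primes in some reduced residue class. So it meets $[x,2x]$ for all large $x$.

Let $\mathcal O\subset\mathbb R$ be the ring generated by the numbers $\sqrt d$, where $d$ is a product of four elements of $[m]$ and $\chi(d)=1$. Fix a $\mathbb Z$-basis $\omega_1,\dots,\omega_r$ of $\mathcal O$. For large $p\in\mathcal P$, the ring $\mathcal O/p\mathcal O$ is a product of fields generated by square roots of quadratic residues. Hence $\mathcal O/p\mathcal O\cong\mathbb F_p^r$.

Given large $X$, choose $p,q\in\mathcal P$ with
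$$M:=hp^2\in[X,4X],\qquad p^{1/(rg^3)}\le q\le2p^{1/(rg^3)}.$$
Fix a homomorphism $\mathcal O\to\mathbb F_p$, through which $\mathcal O$ acts on $\mathbb F_p$.

**Step 1: parabolas.** For a *target* $(a,b)\in\mathbb F_p^2$ and $\lambda,\mu\in[m]$, consider
$$\lambda(u,u^2)+\mu(u',u'^2)=(a,b).\tag{1}$$
Put $s=\lambda+\mu$ and $z=a/s$. The solutions are $u=z+y$, $u'=z-\lambda y/\mu$, where
$$y^2=\frac{\mu(sb-a^2)}{\lambda s^2}.\tag{2}$$
Their number is $1+\chi(\lambda\mu)\big(\frac{sb-a^2}{p}\big)$.

If $h\nmid s$, then $\sum_{\lambda\bmod h}\big(\frac{\lambda(s-\lambda)}{h}\big)=\pm1$. Splitting into blocks of length $h$ gives $|\sum_{\lambda+\mu=s}\chi(\lambda\mu)|\le3m/h+h$. At most $2m/h$ sums $s$ are multiples of $h$. So for every target, (1) has $m^2(1+O(1/h))$ solutions $(\lambda,\mu,u,u')$.

**Step 2: a colouring of $\mathbb F_p$.** Let $L(u)\in\{0,\dots,p-1\}^r$ be the vector of least residues of $\omega_1u,\dots,\omega_ru$. For $\alpha\in\mathcal O$ define an integer matrix $T_\alpha$ by $\alpha\omega_j=\sum_{j'}(T_\alpha)_{jj'}\omega_{j'}$. Then $L(\alpha u)\equiv T_\alpha L(u)\pmod p$.

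The coordinate vectors of the primitive idempotents of $\mathcal O/q\mathcal O$ give a basis $\psi_1,\dots,\psi_r$ of the linear forms on $\mathbb F_q^r$. They satisfy
$$\psi_\nu(T_\alpha Y)=\sigma_\nu(\alpha)\psi_\nu(Y)$$
for ring homomorphisms $\sigma_\nu:\mathcal O\to\mathbb F_q$.

Let $H\ge2$ be an integer, large in terms of $h$. Let $\kappa(u)$ record, for each coordinate of $L(u)$, its parity and which of $H$ equal subintervals of $[0,p)$ contains it.

Suppose $\kappa(z+y)=\kappa(z-y)$. Then the average of $L(z+y)$ and $L(z-y)$ is an integer vector in $[0,p)^r$ congruent to $L(z)$, so it equals $L(z)$. Thus
$$L(z\pm y)=L(z)\pm Y,\qquad Y\in\mathbb Z^r,\quad Y\equiv L(y)\ (\mathrm{mod}\ p),\quad |Y|_\infty\le p/H.\tag{3}$$

Choose $\gamma_1,\dots,\gamma_{g^2}\in\mathbb F_p$ independently and uniformly. Put $\Psi_\nu(u)=(\psi_\nu(L(\gamma_eu)))_{e\le g^2}\in\mathbb F_q^{g^2}$. With $P$ from Lemma 4, define
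$$c_0(u)=\Big(\big(\kappa(\gamma_eu)\big)_{e\le g^2},\ \big(P(\Psi_\nu(u))\big)_{\nu\le r}\Big).$$
This colouring uses $O_h(q^r)=O_h(p^{1/g^3})$ colours.

For a given target, say that $(\lambda,\mu)$ *clashes* if (2) has a root $y\neq0$ with $c_0(z+y)=c_0(z-y)$. A sum $s$ is *bad* if at least $g$ pairs with that sum clash. The target is *bad* if it has at least $g$ bad sums. A target that is not bad has at most $gm+2mg=3m^2/h$ clashing pairs.

**Step 3: what a bad sum forces.** Let $(\lambda_i,\mu_i)$, $i\le g$, be different clashing pairs with sum $s$, and let $y_i$ be their roots. We claim that
$$\big\|\omega_jq^{-1}\gamma_ey_1/p\big\|\le\frac1{2q}\qquad(j\le r,\ e\le g^2),\tag{4}$$
where the numerator is computed in $\mathbb F_p$.

By (2), $\lambda_i\mu_i\lambda_1\mu_1$ is a square modulo $p$, and
$$\lambda_i\mu_1y_i=\beta_iy_1\quad\text{with}\quad\beta_i=\pm\sqrt{\lambda_i\mu_i\lambda_1\mu_1}\in\mathcal O.$$
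Apply (3) to $\gamma_ez\pm\gamma_ey_i$, obtaining vectors $Y_{i,e}$. Then $\lambda_i\mu_1Y_{i,e}\equiv T_{\beta_i}Y_{1,e}\pmod p$. As $H$ is large, all entries on both sides are less than $p/2$ in absolute value. So the two sides are equal in $\mathbb Z^r$.

Fix $\nu$. Put $W=(\psi_\nu(Y_{1,e}))_e$ and $\rho_i=\sigma_\nu(\beta_i)/(\lambda_i\mu_1)$. Reducing modulo $q$ gives
$$\Psi_\nu(z\pm y_i)=\Psi_\nu(z)\pm\rho_iW.$$
The squares $\rho_i^2=\mu_i\lambda_1/(\lambda_i\mu_1)$ are distinct and nonzero, since $q>m^2$. Lemma 4 gives $W=0$.

This holds for every $\nu$, so $q$ divides $Y_{1,e}$. The integer vector $Y_{1,e}/q$ has entries of size at most $p/(2q)$, and is congruent to $L(q^{-1}\gamma_ey_1)$ modulo $p$. This proves (4).

**Step 4: few targets are bad.** A *system* for a target consists of $g$ pairs $(\lambda_i,\mu_i)$ with *distinct* sums $s_i$, together with roots $y_i\in\mathbb F_p$ of the corresponding equations (2). Call the target *degenerate* if some system satisfies $\sum_i\alpha_iy_i=0$, where the $\alpha_i\in\mathcal O$ have coordinates in $(-q,q)$ and are not all zero.

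There are $O_h(q^{rg})=O_h(p^{1/g^2})$ choices of the pairs and the $\alpha_i$. A nonzero $\alpha_i$ has nonzero norm of size $O_h(q^r)<p$, so its image in $\mathbb F_p$ is nonzero. Given these choices and $a\ne0$, the element $b$ must be a root of
$$\prod_{\pm,\dots,\pm}\ \sum_{i=1}^g\pm\alpha_i\sqrt{\frac{\mu_i(s_iB-a^2)}{\lambda_is_i^2}}\ \in\ \mathbb F_p[B].$$
This polynomial has degree at most $2^g$. It is nonzero, because square roots of linear polynomials with distinct zeros are linearly independent. Hence there are $O_h(p^{1+1/g^2})$ degenerate targets.

Now fix a nondegenerate target and one of its $O_h(1)$ systems. Let
$$F(\theta)=\Big|q^{-1}\sum_{0\le j<q}e^{2\pi ij\theta}\Big|^2.$$
This function is nonnegative, has frequencies in $(-q,q)$, and has constant term $1/q$. It is at least $1/3$ when $\|\theta\|\le1/(2q)$. By nondegeneracy and orthogonality,
$$\mathbb E_\gamma\prod_{i\le g}\prod_{j\le r}F(\omega_jq^{-1}\gamma y_i/p)=q^{-rg}.$$
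So the probability that every $y_i$ of the system satisfies (4), in place of $y_1$, is at most $(3/q)^{rg^3}=O_h(1/p)$.

By Step 3, a bad target has such a system. We may therefore fix the $\gamma_e$ so that at most $p^{3/2}$ targets are bad.

**Step 5: translates and lifting.** Choose $\tau_1,\dots,\tau_h\in\mathbb F_p^2$ independently and uniformly. For $\zeta\in\mathbb F_p^2$, join $i,i'\in[h]$, allowing $i=i'$, if $\zeta-\tau_i-\tau_{i'}$ is bad. The probability that some $\zeta$ has five vertex-disjoint edges is at most $p^2h^{10}p^{-5/2}<1$.

Fix translates for which this does not happen. For each $\zeta$, at most eight vertices suffice to meet all edges. So at most $16h$ ordered pairs $(i,i')$ are joined.

Let $U=[h]\times[m]\times\mathbb F_p\times\{0,\dots,h-1\}$. For a label $(i,\lambda,u,j)$, let $(x_1,x_2)$ be the least residues of the point $\tau_i+\lambda(u,u^2)$, and set
$$v=(x_1+jp)+hp\,x_2,\qquad c=(i,\lambda,j,c_0(u)).$$
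Value and colour determine the label. We have $K=|U|^2/M=h^3m^2=g^3/h$. Therefore $|\mathcal C|^K=O_h(p^{1/h})\le M^\delta$.

Write $n=n_0+hp\,n_1$ with $0\le n_0<hp$. A pair of labels is a solution exactly when, for some $\epsilon\in\{0,1\}$,
$$(x_1+jp)+(x_1'+j'p)=n_0+\epsilon hp$$
and the two points add up to $(n_0,n_1-\epsilon)$ in $\mathbb F_p^2$.

For each $\epsilon$, Step 1 gives $h^2m^2(1+O(1/h))$ choices of $(i,\lambda,u,i',\mu,u')$. Each choice admits $n_0/p+O(1)$ pairs $(j,j')$ if $\epsilon=0$, and $h-n_0/p+O(1)$ pairs if $\epsilon=1$. The total is $K(1+O(1/h))$, which proves (a).

Twins share $i,i',\lambda,\mu,j,j'$, and hence also $\epsilon$. So they come from the two roots of one equation (2), for a clashing pair. Thus each solution has at most one twin. The number of solutions with a twin is at most
$$2\cdot h\cdot2\,(h^2\cdot3m^2/h+16h\cdot m^2)=76K/h.$$
This proves (b). ∎

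## 3. Proof of Theorem 1

### 3.1. Digits

We choose integers $10=t_0\le t_1\le\cdots$ and coloured bases $U_i$ modulo $M_i$ recursively. The basis $U_i$ comes from Proposition 3 with parameter $\exp(-2^{t_i+2})$. It has constant $K_i$ and colour set $\mathcal C_i$. We take $M_0$ large, and obtain $M_{i+1}$ by using $X=M_i^{1+1/\sqrt{t_i}}$.

The sequence $t_i$ tends to infinity in steps of 1, and each step may be delayed as long as we wish. With long enough delays, Proposition 3 always applies and
$$1+t_i^{-1/2}\le\frac{\log M_{i+1}}{\log M_i}\le1+2t_i^{-1/2}.\tag{5}$$

Put $Q_i=M_0\cdots M_{i-1}$. Write integers as $a=\sum a_iQ_i$ with $0\le a_i<M_i$. Say that $a$ has *level* $l$ if $Q_l\le a<Q_{l+1}$.

From now on $n$ is large, $k$ is its level, $t=t_k$, and $\delta=\exp(-2^{t+1})$. Define
$$\Lambda(n)=\log M_k.$$
The ratios in (5) tend to 1, so $\Lambda(n)=o(\log n)$. Summing geometric series in (5) gives $n\le M_k^{1+\sqrt t}$ and the first inequality below. The second then follows from the upper bound in (5), for some $\eta=\eta(t)>0$:
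$$Q_{k-t}\le M_k,\qquad M_{k-3t}\ge n^{4\eta}.\tag{6}$$

The finitely many constants implicit in $O_t(\cdot)$ below do not depend on the delays or on $f$. We may therefore choose the delays so that, for large $n$:

- $k\ge3t$, and $t_i\ge t-1$ for $i\ge k-3t$, so these $U_i$ satisfy Proposition 3 with parameter $\delta$;
- each quantity $O_t(1)$ is at most $\log M_k$, and is thus $o(f(n))$;
- each quantity $O_t((\log n)^3)$ is at most $n^{\eta/2}$.

We will use one consequence of Proposition 3(a). An interval of $Y$ residues modulo $M_i$ contains the values of at most
$$2\sqrt{K_iY}\tag{7}$$
labels. Indeed, their pairwise sums occupy at most $2Y$ residues, each with at most $2K_i$ solutions.

### 3.2. The random set

The *window* of level $l$ is $W_l=\{i:l-t_l\le i\le l-6\}$. Fix a large $l_0$. A *candidate* $x$ is an integer $a$ of some level $l\ge l_0$, together with labels $u_i\in U_i$ of value $a_i$ for all $i\in W_l$.

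The *signature* of $x$ consists of $l$, the digits $a_i$ for $i\notin W_l$, and the colours $c(u_i)$ for $i\in W_l$.

Let $\rho(a)=\sqrt{f(a)/(\pi a)}$ and $a^*=a_lQ_l+a_{l-1}Q_{l-1}$. The *weight* of $x$ is
$$w(x)=\rho(a^*)\prod_{i\in W_l}\frac{M_i}{|U_i|}.$$
It depends only on the signature. Since $|U_i|\ge\sqrt{M_i}$,
$$w(x)\le\sqrt{f(a)/a_l}\prod_{i<l,\ i\notin W_l}M_i^{-1/2}.\tag{8}$$
By (6), this is at most 1 if $l_0$ is large.

Select each signature independently, with probability equal to its weight. Let $A$ be the set of integers that underlie a candidate with selected signature.

### 3.3. The graph of representations

A *representation* is an ordered pair $(x,x')$ of candidates whose integers $a,a'$ sum to $n$. Write $l,l'$ for their levels. The larger level is $k-1$ or $k$. The representation is *near* if $l,l'\ge k-3$, and *far* otherwise.

Define a graph $G_n$ on the signatures that occur in representations. Distinct signatures $\sigma,\sigma'$ form an edge $e$ if some representation has signatures $(\sigma,\sigma')$. Let $m_e$ be the number of such representations, and put $p_e=w(\sigma)w(\sigma')$. Each edge is near or far, according to its levels.

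**Lemma 5.** *For large $n$ the following hold.*

*(A) Every edge has $m_e\le2^t$. Only $O_t(1)$ representations have two equal signatures.*

*(B) We have $\mu:=\sum_{e\text{ near}}p_e\sim f(n)/2$. The near edges with $m_e>1$ contribute $O(t\delta\mu)$ to this sum.*

*(C) We have $\sum_{e\text{ far}}p_e\le n^{-\eta}$.*

*(D) At any vertex, after discarding $O_t(1)$ far edges, the remaining neighbours have total weight at most $n^{-\eta}$.*

*(E) As $n$ ranges over level $k$, the set of near edges, together with their multiplicities, takes at most $M_k^{11}$ values.*

*Proof.* We always build representations from the lowest digit upwards. Thus the incoming carry is known at each position.

**(A)** Fix both signatures. Outside $W_l\cap W_{l'}$, one of the two digits is prescribed and determines the other. Any label there is determined by its value and colour. At a position in $W_l\cap W_{l'}$ there are at most two choices, by Proposition 3(b). Hence $m_e\le2^t$.

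If $m_e>1$, then every representation on $e$ uses, at some position, a solution that has a twin. To see this, take the lowest position at which it differs from another representation on $e$.

If the two signatures are equal, then $l=l'\in\{k-1,k\}$ and $2a\equiv n\pmod{Q_{l-t_l}}$. This leaves at most two choices below the window. There are $O_t(1)$ choices inside the window, and the part above it is then determined.

**(B)** Let
$$\nu_l(a)=\prod_{i\in W_l}\frac{M_i}{|U_i|}\,\#\{u\in U_i:v(u)=a_i\}.$$
Let $l,l'\in[k-3,k]$, and let $I$ be an interval of $Q_{k-5}$ consecutive integers. We claim that
$$\sum_{a\in I}\nu_l(a)\nu_{l'}(n-a)=(1+O(t\delta))\,Q_{k-5}.\tag{9}$$

The summand depends only on $a\bmod Q_{k-5}$. At position $i\le k-6$ the number of choices is $M_i$, $|U_i|$ or $(1+O(\delta))K_i$, according as $i$ lies in neither window, one window or both. After normalisation, these numbers become $M_i$, $M_i$ and $(1+O(\delta))M_i$. This proves (9). By Proposition 3(b), the same count shows that the choices involving a solution with a twin contribute $O(t\delta)Q_{k-5}$.

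Split $[Q_{k-3},n-Q_{k-3}]$ into such intervals. On each of them, $\rho(a^*)\rho((n-a)^*)$ is constant up to a factor $1+o(1)$, and is asymptotic to $\rho(a)\rho(n-a)$.

Only $O(1)$ intervals are incomplete or contain a change of level. On these we use (9), and its version for twins, as upper bounds. Their total contribution is $O(f(n)Q_{k-5}/Q_{k-3})=o(f(n))$. Therefore
$$\sum_{(x,x')\text{ near}}w(x)w(x')\sim\sum_{Q_{k-3}\le a\le n-Q_{k-3}}\rho(a)\rho(n-a)\sim\frac{f(n)}\pi\int_0^1\frac{dy}{\sqrt{y(1-y)}}=f(n).$$
Here we used that $f(a)\le f(n)$, and that $f(a)\sim f(n)$ uniformly for $\varepsilon n\le a\le n$, for each fixed $\varepsilon>0$. Representations involving a twin contribute $O(t\delta f(n))$. Together with (A) and its proof, this gives (B).

**(C)** By symmetry, let $l\ge k-1$ and $l'\le k-4$. Sum $\nu_{l'}(a')\nu_l(n-a')$ over $0\le a'<Q_{l'+1}$.

As in (9), the positions $i\le l'$ contribute $O_t(Q_{l'+1})$. By (7), each factor of $\nu_l$ with $i>l'$ is at most $2\sqrt{M_i}$. So the sum is $O_t(\sqrt{Q_{l'+1}Q_{k-3}})$.

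The two factors $\rho$ have product at most $f(n)/\sqrt{Q_{l'}Q_{k-1}}$. This pair of levels therefore contributes
$$O_t(f(n))\sqrt{\frac{M_{l'}}{M_{k-3}M_{k-2}}}=O_t\big(f(n)n^{-2\eta}\big).$$
There are $O(\log n)$ pairs of levels, so (C) follows.

**(D)** Fix the signature of $x$, of level $l$. If $l'<l-t_l$, then $a'<Q_{l-t_l}$. The signature determines $a\bmod Q_{l-t_l}$, and hence $a'$. We discard these $O_t(1)$ edges, which are far.

For each remaining $l'$, we sum the bound (8) for $w(x')$ over all representations. The positions contribute as follows.

- If $i\in W_{l'}$, or if $i\in W_l$ and $i>l'$, there are $O_t(1)$ choices.
- If $i<l'$ and $i\in W_l\setminus W_{l'}$, there are at most $\sqrt{K_iM_i}$ choices, and (8) supplies a factor $M_i^{-1/2}$.
- If $i=l'\in W_l$, the sum of $(a'_{l'})^{-1/2}$ over the choices is $O_t(\log n)$, by (7) and dyadic summation.
- If $i$ is in neither window, there is at most one choice. When $i<l'$, (8) also supplies a factor $M_i^{-1/2}$.

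At most $2t$ positions lie in a window. So the sum is
$$O_t\big((\log n)^2\big)\prod_{i<l',\ i\notin W_l\cup W_{l'}}M_i^{-1/2}.$$
If $l'\ge l$, the product includes $i=l'-1\ge k-2$. If $l-t_l\le l'<l$, it includes $i=k-2t-2$. In both cases it is at most $n^{-2\eta}$, by (6). Summing over $l'$ proves (D).

**(E)** The positions $k-t\le i\le k-9$ lie in both windows of every near representation. For each such $i$ and each incoming carry $\epsilon\in\{0,1\}$, list the triples
$$(c(u),\ c(u'),\ \text{outgoing carry})$$
over the at most $2K_i$ solutions $(u,u')$ for $n_i-\epsilon$.

Signatures see only colours at these positions, and different positions interact only through carries. So these lists, together with $n\bmod Q_{k-t}$ and $\lfloor n/Q_{k-8}\rfloor$, determine the near edges and their multiplicities.

The number of possible collections of lists is at most
$$\prod_i(3|\mathcal C_i|^2)^{4K_i}=O_t(M_k^{8t\delta})\le M_k.$$
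By (6), the other two data take at most $M_k\cdot M_k^9$ values. ∎

### 3.4. Overlaps are negligible

Call an edge *present* if both its ends are selected. We use the following observation. Suppose the probabilities that the sets in some family are entirely selected sum to $\theta$. Then the probability that $D$ pairwise disjoint members are entirely selected is at most $\theta^D$.

Take $D=\lceil8/\eta\rceil$ and apply the observation to three kinds of family:

- the undiscarded neighbours of each of the $O_t(n)$ vertices, where $\theta\le n^{-\eta}$ by (D);
- the far edges, where $\theta\le n^{-\eta}$ by (C);
- the paths of two near edges, where $\theta\le2\mu n^{-\eta}\le n^{-\eta/2}$ by (D).

By Borel–Cantelli, almost surely the following holds for all large $n$. The graph of present edges has maximum degree $O_t(1)$. Moreover, some $O_t(1)$ vertices meet every present far edge and every present path of two near edges. Hence all but $O_t(1)$ present edges are near edges that meet no other present near edge. Call these edges *isolated*.

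Let $X_n$ be the number of present near edges. Let $Y_n$ be the maximum of $\sum_{e\in\mathcal M}m_e$ over matchings $\mathcal M$ of present near edges. Then
$$2X_n-O_t(1)\le r_A(n)\le2Y_n+O_t(1).\tag{10}$$

The upper bound follows from (A). For the lower bound, different isolated edges give different unordered pairs $\{a,n-a\}$. Indeed, suppose representations $(x,x')$ and $(y,y')$ on different isolated edges had the same underlying integers. Then $(x,y')$ would give a present near edge joining those two edges, a contradiction.

### 3.5. Concentration

Fix $0<\varepsilon<1$. Janson's inequality [J] states that
$$\mathbb P(X_n\le(1-\varepsilon)\mu)\le\exp\Big(-\frac{\varepsilon^2\mu^2}{2(\mu+\Delta)}\Big).$$
Here $\Delta$ is the expected number of ordered pairs of distinct, intersecting, present near edges. By (D), $\Delta\le2\mu n^{-\eta}\le\mu$. So this probability is at most $e^{-\varepsilon^2\mu/4}$.

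For the upper tail we bound all moments at once. Expanding the product over an optimal matching gives
$$\exp(\varepsilon Y_n)\le\sum_{\mathcal M}\prod_{e\in\mathcal M}\big(\exp(\varepsilon m_e)-1\big),$$
where $\mathcal M$ runs over all matchings of present near edges. The edges of a matching are present independently. Hence, by (A) and (B),
$$\log\mathbb E\exp(\varepsilon Y_n)\le\sum_{e\text{ near}}p_e\big(\exp(\varepsilon m_e)-1\big)\le\big(\varepsilon+\varepsilon^2+O(t\delta\exp(2^t))\big)\mu.$$
Since $t\delta\exp(2^t)\to0$, Markov's inequality gives $\mathbb P(Y_n\ge(1+2\varepsilon)\mu)\le e^{-\varepsilon^2\mu/4}$ for large $n$.

Both tail events depend on $n$ only through the near edges and their multiplicities. By (E), the probability that either occurs for some $n$ of level $k$ is at most
$$2M_k^{11}\exp(-\varepsilon^2f(Q_k)/12).$$
This is at most $1/M_k$ for large $k$, because $f(Q_k)/\log M_k\to\infty$.

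Apply Borel–Cantelli for each rational $\varepsilon$. With (10) and (B), this gives $r_A(n)\sim f(n)$ almost surely. ∎

## 4. Proof of Theorem 2

This proof does not use Proposition 3. It uses the following form of Ruzsa's construction [R].

**Lemma 6.** *For every large prime $p$ there is $R\subseteq\mathbb Z/p\mathbb Z$ such that every residue has between $1$ and $O(1)$ representations as a sum of two elements of $R$. Moreover, $R$ is a union of twelve pieces, and within each piece every nonzero difference occurs $O(1)$ times.*

*Proof.* Take a prime $\ell\in[\sqrt p,2\sqrt p]$. There are at least $(\ell-3)/2$ elements $w\in\mathbb F_\ell$ for which $1-w^2$ is a nonresidue. Fix one with $w\ne\pm2$.

Consider the three parabolas $\{\lambda(u,u^2):u\in\mathbb F_\ell\}$ with $\lambda\in\{1,1+w,1-w\}$. By the computation (2), any two of them, equal or not, represent a given point at most twice. The pairs $(1,1)$ and $(1+w,1-w)$ together represent every point. Within one parabola, each nonzero difference occurs at most once.

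Map $(x,y)\mapsto x+\ell y\bmod p$, using least residues. Translate each of the three images by $0,-\ell,-\ell^2,-\ell-\ell^2$. These translates absorb the carries, so the union $R$ of the twelve pieces is a basis. For two given pieces, a prescribed sum or difference modulo $p$ leaves $O(1)$ possibilities for $(x\pm x',y\pm y')$. This gives the upper bounds. ∎

As in (7), an arithmetic progression modulo $p$ with nonzero difference and $Y\ll p$ terms has $O(\sqrt Y)$ terms in $R$. We call this the *progression bound*. In particular, $|R|\ll\sqrt p$.

We also use Chernoff's bound. If the variables $X_i\in[0,D]$ are independent and their means sum to at most $\mu$, then
$$\mathbb P\Big(\sum X_i\ge y\Big)\le(e\mu/y)^{y/D}.\tag{11}$$

**Construction.** For each large $k$ take a prime $p_k\in(2^k,2^{k+1})$ and a set $R_k\subseteq\{0,\dots,p_k-1\}$ from Lemma 6. Put $I_k=[4^{k+1},4^{k+3})$. For all $k$ and $b\in R_k$, choose independent uniform residues $\tau_{k,b}$ modulo $p_k$. Define
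$$A_{k,b}=\{b+p_ky\in I_k:\ y\in R_k+\tau_{k,b}\ (\mathrm{mod}\ p_k)\},\qquad A_k=\bigcup_{b\in R_k}A_{k,b},\qquad A=\bigcup_kA_k.$$

Whatever the translates are, every residue modulo $p_k^2$ has between $1$ and $O(1)$ representations by residues of $A_k$. To see this, first choose $b,b'$, and then $y,y'$. Hence $r_{A_k}=O(1)$. Taking one summand within $p_k^2/2$ of $n/2$ shows that $A_k+A_k$ contains every integer $n\in[4^{k+2},4^{k+3})$. So $A$ is an asymptotic basis.

**A single set $A_{k,b}$.** Let $S$ be a fixed set with at most $s$ elements in $I_k\cap(b+p_k\mathbb Z)$. Put $X=|A_{k,b}\cap S|$. Then, for an absolute constant $C_0$,
$$X\le s,\qquad\mathbb EX\ll s/\sqrt{p_k},\qquad\mathbb E\big[X^2\mathbf 1_{X>C_0}\big]\ll s^2/p_k.\tag{12}$$

The first two bounds are immediate. For the third, note that each residue $y$ modulo $p_k$ corresponds to at most 64 integers $b+p_ky\in I_k$. So if $X>C_0$, there are $\gg X^2$ pairs whose residues $y$ are distinct and lie in one translated piece of $R_k$. By Lemma 6, any given pair has this property with probability $O(1/p_k)$.

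**Sums across scales.** Fix a large $k$ and an integer $n$. Put $N=2^k$, $J=k/\log k$ and $B=\bigcup_{j<k}A_j$. We show that, with probability $1-O(N^{-4})$,
$$|A_k\cap(n-B)|\ll J.\tag{13}$$
In each of the three steps below, (11) gives failure probability $O(N^{-4})$ once the implied constant in the conclusion is large enough.

*Step 1: every class modulo $p_k$ contains $O(J)$ elements of $B$.*

Each $A_{j,b}$ contributes $O(1)$ elements to a class, since $|I_j|\ll p_jp_k$. The class meets $I_j$ in a progression of $O(1+4^j/N)$ terms. By the progression bound, $O(1+2^j/\sqrt N)$ of these lie in $R_j$ modulo $p_j$. Each of those belongs to $A_j$ with probability $O(2^{-j/2})$.

The total mean is therefore $\ll\sum_{j<k}(2^{-j/2}+2^{j/2}/\sqrt N)\ll1$. Apply (11), using $J\log J\asymp k$, and sum over the classes.

*Step 2: the set $S=\{a:\ (n-a)\bmod p_k\in R_k\}$ satisfies $|B\cap S|\ll\sqrt N$.*

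By the progression bound, (12) applies to $X_{j,b}=|A_{j,b}\cap S|$ with $s\ll\sqrt{p_j}$. So these $O(\sqrt N)$ independent variables each have size $O(\sqrt N)$ and second moment $O(1)$.

The variables $X_{j,b}\mathbf 1_{X_{j,b}\le N^{1/4}}$ have total mean $O(\sqrt N)$. Apply (11) to them with $D=N^{1/4}$. The remainders have total mean $O(N^{1/4})$. Apply (11) to them with $D\asymp\sqrt N$.

*Step 3: conclusion.*

Condition on a set $B$ satisfying Steps 1 and 2. For $b\in R_k$, let $s_b$ count the elements of $n-B$ in the class $b$ modulo $p_k$. Then $s_b\ll J$ and $\sum_bs_b\ll\sqrt N$. The variables $X_b=|A_{k,b}\cap(n-B)|$ are independent.

By (12), the variables $X_b\mathbf 1_{X_b\le C_0}$ have total mean $O(1)$. The remainders each have size $O(J)$, and their total mean is $\ll\sum_bs_b^2/N\ll J/\sqrt N$. By (11), both sums are $O(J)$. This proves (13).

By a union bound and Borel–Cantelli, almost surely (13) holds for all large $k$ and all $0\le n<2\cdot4^{k+3}$. Finally,
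$$r_A(n)\le\sum_{k:\ 4^{k+1}\le n<2\cdot4^{k+3}}\Big(r_{A_k}(n)+2\Big|A_k\cap\Big(n-\bigcup_{j<k}A_j\Big)\Big|\Big).$$
The sum has at most three terms, so $r_A(n)\ll\log n/\log\log n$. Adding finitely many integers to $A$ makes $A+A=\mathbb N$ and changes $r_A$ by $O(1)$. ∎
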